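# The second term of the successive minima of projective toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sombra computed Zhang's successive minima of a projective toric variety for the Fubini–Study height. They are attained at torsion points. We show that the minima taken over non-torsion points of degree at most $D$ exceed Sombra's values by $(\mathfrak c\,V+o(1))D^{-2}$. Here $V>0$ is an explicit combinatorial invariant and $\mathfrak c$ is a universal constant with $1/18\le \mathfrak c<0.356$. We also prove an explicit lower bound of order $D^{-2}$, valid for every $D$, when degrees are taken over $\mathbb Q^{\rm ab}$. This is the analogue of Lehmer's conjecture for the Fubini–Study height, with the optimal exponent and no logarithmic loss. It implies the $L^p$ Lehmer conjecture of Fili and Miner for every $p\ge2$.

## 1. Introduction

For a place $v$ of a number field $F$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. We write $\hat h$ for the Weil height. The Fubini–Study height of $\xi\in\mathbb P^N(F)$ is
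$$h(\xi)=\sum_{v\mid\infty}n_v\log\Big(\sum_j|\xi_j|_v^2\Big)^{1/2}+\sum_{v\nmid\infty}n_v\log\max_j|\xi_j|_v .$$

Let $A=\{a_0,\dots,a_N\}\subset\mathbb Z^n$, and let $r$ be the dimension of the polytope $\operatorname{Conv}(A)$. The torus $\mathbb G_m^n$ acts on $\mathbb P^N$ by $t*\xi=(t^{a_0}\xi_0:\dots:t^{a_N}\xi_N)$. The toric variety $X_A$ is the closure of the orbit of $(1:\dots:1)$, and it has dimension $r$. Zhang's successive minima [Zh] of a set $\Sigma\subset X_A(\overline{\mathbb Q})$ are
$$\mu_i(\Sigma)=\sup_W\ \inf\{h(\xi):\xi\in\Sigma\setminus W\},$$
where $W$ runs over the Zariski closed subsets of $X_A$ of codimension at least $i$.

### 1.1 Known results

Let $N_A(k)$ be the minimum of $|A\cap P|$ over the $k$-dimensional faces $P$ of $\operatorname{Conv}(A)$. The main theorem of Sombra [So] is
$$\mu_i(X_A)=\tfrac12\log N_A(r-i+1)\qquad(1\le i\le r+1).\tag{1.1}$$
Burgos Gil, Philippon and Sombra [BPS] extended this to all semipositive toric metrics on ample divisors. With Rivera-Letelier [BPRS], they proved equidistribution and the Bogomolov property for a class of toric heights that includes $h$. See also [FPP] for $\mathbb P^1$.

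Call $\xi$ *torsion* if all ratios of its nonzero coordinates are roots of unity. The values (1.1) are attained at torsion points. The results above do not say how closely the other points of a given degree can approach them.

To my knowledge, the best available answer comes from lower bounds for the Weil height, through inequality (4.2) below. For points of degree $D$:

* Dobrowolski's theorem [Do] gives a gap $\gg D^{-2}(\log\log D/\log D)^6$.
* Amoroso–Zannier [AZ] and Amoroso–Delsinne [ADe] give $D^{-2}$ divided by a power of $\log D$, when $D$ is the degree over $\mathbb Q^{\rm ab}$.

Removing the logarithms by this route would require Lehmer's conjecture and its relative version, which are open. Dimitrov's solution of the Schinzel–Zassenhaus conjecture [Di] has no logarithmic loss. However, it controls only the largest conjugate, and so gives a gap of order $D^{-3}$.

### 1.2 New results

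The height is invariant under the torsion subgroup of $\mathbb G_m^n$, so we use degrees with the same invariance:
$$d(\xi)=\min_{\zeta\ \rm torsion}[\mathbb Q(\zeta*\xi):\mathbb Q],\qquad d^{\rm ab}(\xi)=[\mathbb Q^{\rm ab}(\xi):\mathbb Q^{\rm ab}]\le d(\xi).$$
For an integer $D\ge1$, let $\mu_i(X_A;D)$ be the $i$-th minimum of the set of non-torsion points with $d(\xi)\le D$. Define $\mu_i^{\rm ab}(X_A;D)$ in the same way using $d^{\rm ab}$. We take $1\le i\le r$, since the last minimum in (1.1) comes from the fixed points of the action.

By Lemma 4.1, $\mu_i(X_A;D)$ is also the least height of a non-torsion point of ordinary degree at most $D$ lying in an orbit of dimension at least $r-i+1$.

For a finite set $B\subset\mathbb Z^n$ with $|B|\ge2$, let $L_B$ be the lattice generated by the differences of its elements. Put
$$V(B)=\min_{0\ne w\in\operatorname{Hom}(L_B,\mathbb Z)}\ \frac1{|B|^2}\sum_{\{a,b\}\subset B}w(a-b)^2 .$$
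This is the least variance of a non-constant integer-valued affine function on $B$. Let $V_A(k)$ be the minimum of $V(A\cap P)$ over the $k$-dimensional faces $P$ with $|A\cap P|=N_A(k)$.

For an algebraic unit $\varepsilon$ of degree $d$, with conjugates $\varepsilon_1,\dots,\varepsilon_d$, put $S(\varepsilon)=d\sum_j(\log|\varepsilon_j|)^2$. Define
$$\mathfrak c=\inf\{S(\varepsilon):\varepsilon\text{ is a unit and not a root of unity}\}.$$

**Theorem A.** *We have $\frac1{18}\le\mathfrak c<0.356$. For every $A$ and every $1\le i\le r$, with $k=r-i+1$,*
$$\mu_i(X_A;D)=\frac12\log N_A(k)+\frac{\mathfrak c\,V_A(k)}{D^2}+o(D^{-2})\qquad(D\to\infty).$$

For $\mathbb P^r$, one has $N_A(k)=k+1$ and $V_A(k)=k/(k+1)^2$. For the Segre embedding of $(\mathbb P^1)^r$, one has $N_A(k)=2^k$ and $V_A(k)=1/4$.

**Theorem B.** *(i) Let $\xi\in\mathbb P^N(\overline{\mathbb Q})$ be a non-torsion point with exactly $M$ nonzero coordinates and $d^{\rm ab}(\xi)\le D$. Then*
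$$h(\xi)\ge\frac12\log M+\frac1{36\,M D^2}.$$
*For every $M\ge2$ and $D\ge1$, the statement becomes false if $36$ is replaced by $4$.*

*(ii) For every $A$, every $D\ge1$ and every $1\le i\le r$, with $k=r-i+1$,*
$$\frac12\log N_A(k)+\frac1{36\,N_A(k)D^2}\le\mu_i^{\rm ab}(X_A;D)\le\mu_i(X_A;D).$$

Thus $\mu_i^{\rm ab}(X_A;D)-\mu_i(X_A)$ also has exact order $D^{-2}$. Sombra's formula (1.1) is the leading term of these results. The expansion in Theorem A extends to smooth positive toric metrics (Remark 5.2), and so also refines [BPS] for those metrics.

The arithmetic core of the paper is an inequality for a single number. For $\alpha\in\overline{\mathbb Q}^\times$, put $E(\alpha)=E_\infty(\alpha)+E_{\rm fin}(\alpha)$, where
$$E_\infty(\alpha)=\sum_{v\mid\infty}n_v\log\cosh\big(\log^+|\alpha|_v\big),\qquad E_{\rm fin}(\alpha)=\sum_{v\nmid\infty}n_v\log^+|\alpha|_v .$$

**Theorem C.** *If $\alpha\ne0$ is not a root of unity and $D=[\mathbb Q^{\rm ab}(\alpha):\mathbb Q^{\rm ab}]$, then*
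$$E(\alpha)\ge\frac1{72D^2}.$$

For an algebraic integer, it follows that the *root mean square* of $\log^+|\alpha_j|$ over the conjugates is at least $1/(6D)$. Dimitrov proved a bound of this order for the *maximum*.

Let $h_p(\alpha)$ be the $L^p$ norm of $(\log|\alpha|_v)_v$ with respect to the weights $n_v$. Fili and Miner [FM, Conjecture 1] conjectured that, for each $1\le p\le\infty$, the product $[\mathbb Q(\alpha):\mathbb Q]\,h_p(\alpha)$ is bounded away from zero outside the roots of unity. The case $p=1$ is Lehmer's conjecture. The case $p=\infty$ is Dimitrov's theorem, and to my knowledge it was the only known case.

**Corollary D.** *Let $\alpha\neq0$ have degree $d$ over $\mathbb Q$, and suppose it is not a root of unity.*

*(i) For $2\le p\le\infty$, we have $d\,h_p(\alpha)\ge1/\sqrt{18}$.*

*(ii) If $\alpha$ is an algebraic integer, it has a conjugate of modulus at least $\theta_0^{1/d}$, where $\theta_0=1.3247\ldots$ is the real root of $x^3-x-1$.*

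Part (ii) improves the constant $2^{1/4}=1.189\ldots$ of [Di, Theorem 1]. We do not determine the exact value of $\mathfrak c$, and we obtain no result for $p<2$.

### 1.3 Method

We follow Dimitrov [Di] in applying a rationality criterion to a square root which is $2$-adically integral and holomorphic outside a *hedgehog*, that is, a finite union of segments $[0,a_j]$. The treatment of ramification at $2$ goes back to Amoroso–Dvornicich [ADv] and Amoroso–Zannier [AZ], and is also used in [Di].

Dimitrov bounds the capacity of the hedgehog by a theorem of Dubinin [Du], which involves only the longest spike. The new ingredient here is Proposition 2.1, in which each spike costs only the square of the logarithmic length by which it leaves the unit disc. To obtain the exact second term in Theorem A, we also use the Amoroso–David theorem [AD].

## 2. The capacity of a hedgehog

Write $\operatorname{cap}$ for logarithmic capacity; see [Ra] for the standard facts used below. Put $\kappa=1+1/\sqrt2$.

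**Proposition 2.1.** *Let $a_1,\dots,a_J\in\mathbb C^\times$ lie on at most $s$ rays from the origin, and let $K=\bigcup_j[0,a_j]$. Then*
$$\log\operatorname{cap}K\le\kappa\Big(\Lambda-\frac5{18s}\Big),\qquad\text{where }\ \Lambda=2\sum_{j=1}^J\log\cosh\big(\tfrac12\log^+|a_j|\big).$$

Let $\lambda$ be the uniform probability measure on the unit circle, so that $\int\log|z-\zeta|\,d\lambda(\zeta)=\log^+|z|$. Put
$$\mathcal D(f)=\frac1{2\pi}\int_{\mathbb C}|\nabla f|^2.$$
Let $\mathcal W$ be the space of real continuous functions on the Riemann sphere whose distributional gradient lies in $L^2(\mathbb C)$.

For a compact set $K\subset\mathbb C$ of positive capacity, with equilibrium measure $\nu_K$, put
$$p_K(z)=\int\log|z-\zeta|\,d(\lambda-\nu_K)(\zeta).$$
For a compactly supported signed measure of total mass zero and finite logarithmic energy, the energy equals $\mathcal D$ of the potential [La, Chapter I, §4]. Expanding the energy of $\lambda-\nu_K$ gives
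$$\mathcal D(p_K)=-\log\operatorname{cap}K+2\int\log^+|z|\,d\nu_K.\tag{2.1}$$

We use the following form of Dirichlet's principle.

**Lemma 2.2.** *If $f\in\mathcal W$ and $f(z)=\log^+|z|$ on $K$, then*
$$\log\operatorname{cap}K\le\mathcal D(f)+2\int f\,d\lambda.$$

*Proof.* We have $\Delta p_K=2\pi(\lambda-\nu_K)$. Hence every smooth compactly supported function $g$ satisfies
$$2\int g\,d(\nu_K-\lambda)=\frac1\pi\int\nabla g\cdot\nabla p_K\le\mathcal D(g)+\mathcal D(p_K).$$
The inequality between the outer terms extends to all $g\in\mathcal W$. Indeed, after subtracting a constant we may assume $g(\infty)=0$. Replace $g$ by the compactly supported function $\operatorname{sgn}(g)\max(|g|-\epsilon,0)$, and then mollify. These operations do not increase $\mathcal D$, and they approximate $g$ uniformly.

Now take $g=f$ and use (2.1). The two integrals against $\nu_K$ cancel. ∎

*Proof of Proposition 2.1.* We construct one function for the spikes and another for the gaps between them.

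**The spikes.** Let $|a|=e^t>1$, and let $K_a$ be the union of the closed unit disc and $[0,a]$. After a rotation, $z\mapsto z+1/z$ maps the complement of $K_a$ conformally onto the complement of $[-2,2\cosh t]$. Therefore
$$\operatorname{cap}K_a=\frac{2+2\cosh t}{4}=\cosh^2(t/2).$$
The Green function
$$g_a(z)=\int\log|z-\zeta|\,d\nu_{K_a}(\zeta)-\log\operatorname{cap}K_a$$
is continuous and non-negative on $\mathbb C$, and it vanishes on $K_a$. Integrating it against $\lambda$ gives $\int\log^+|\zeta|\,d\nu_{K_a}=\log\operatorname{cap}K_a$. By (2.1), the function
$$u_a=\log^+|z|-g_a=p_{K_a}+\log\operatorname{cap}K_a$$
lies in $\mathcal W$ and satisfies
$$\mathcal D(u_a)=\log\operatorname{cap}K_a=2\log\cosh(t/2).$$

For $|a|\le1$, put $u_a=0$. In all cases $u_a$ vanishes on the unit disc, and $u_a\le\log^+|z|$ with equality on $[0,a]$.

Let $u=\max_ju_{a_j}\in\mathcal W$. Then $u=0$ on the unit disc and $u=\log^+|z|$ on $K$. At almost every point, $\nabla u$ equals one of the $\nabla u_{a_j}$. Hence $\mathcal D(u)\le\Lambda$.

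**The gaps.** The rays through the $a_j$ cut the plane into at most $s$ sectors, whose openings add up to $2\pi$. On the sector $\theta\le\arg z\le\theta+b$, define
$$w\big(e^{y+i(\theta+x)}\big)=\frac{2b}{\pi^2}\,\sin\Big(\frac{\pi x}b\Big)\,e^{-\pi|y|/b}\qquad(0\le x\le b,\ y\in\mathbb R),$$
and put $w(0)=w(\infty)=0$. Then $w$ is continuous and vanishes on all the rays. On this sector,
$$\int_0^b\!\!\int_{\mathbb R}(w_x^2+w_y^2)\,dy\,dx=\frac{4b^2}{\pi^3}=\int_0^bw|_{y=0}\,dx .$$
The Dirichlet integral is conformally invariant. So $w\in\mathcal W$, and Cauchy–Schwarz gives
$$\beta:=\mathcal D(w)=\int w\,d\lambda=\frac2{\pi^4}\sum_{\rm sectors}b^2\ge\frac8{\pi^2s}.$$
Exactly half of $\mathcal D(w)$ comes from $|z|>1$.

**Conclusion.** The function $f=u-w/\kappa$ equals $\log^+|z|$ on $K$, and $\int f\,d\lambda=-\beta/\kappa$. Since $\nabla u$ vanishes on the unit disc,
$$\mathcal D(f)\le\Lambda+\frac{\beta}{\kappa^2}+\frac2\kappa\sqrt{\frac{\Lambda\beta}2}\le\Big(1+\frac1{\sqrt2}\Big)\Big(\Lambda+\frac\beta{\kappa^2}\Big)=\kappa\Lambda+\frac\beta\kappa .$$
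Lemma 2.2 now gives
$$\log\operatorname{cap}K\le\kappa\Lambda-\frac\beta\kappa\le\kappa\Big(\Lambda-\frac8{\pi^2\kappa^2s}\Big).$$
Finally, $\pi^2\kappa^2=28.76\ldots<144/5$, so $8/(\pi^2\kappa^2)>5/18$. ∎

## 3. Proof of Theorem C

We use the following case of the Pólya–Bertrandias criterion; see [Am, Théorème 5.4.6] or [Di, §4].

**Rationality criterion.** *Let $F$ be a number field and $f=\sum f_jT^j\in F[[T]]$. Assume the following.*

* *For each finite place $v$ there is $\rho_v\ge1$, equal to $1$ for almost all $v$, such that $|f_j|_v\le\rho_v^{\,j}$ for all $j$.*
* *For each embedding $\iota:F\to\mathbb C$ there is a compact set $K_\iota\subset\mathbb C$, with connected complement, such that $(\iota f)(1/z)$ is the expansion at $\infty$ of a function holomorphic outside $K_\iota$.*

*If $f$ is not rational, then*
$$\frac1{[F:\mathbb Q]}\sum_\iota\log\operatorname{cap}K_\iota+\sum_{v\nmid\infty}n_v\log\rho_v\ge0.\tag{3.1}$$

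Both $E_\infty$ and $E_{\rm fin}$ are invariant under Galois conjugation and under multiplication by roots of unity. Integrating $\tanh2t\le2\tanh t$ gives
$$\log\cosh2t\le4\log\cosh t\qquad(t\ge0).\tag{3.2}$$
In particular, $E(\alpha^2)\le4E(\alpha)$.

### Step 1. Normalisation

We argue by induction on $D$. If $\alpha^2$ has degree $D/2$ over $\mathbb Q^{\rm ab}$, then $E(\alpha)\ge E(\alpha^2)/4\ge1/(72D^2)$. We may therefore assume that $\alpha^2$ has degree $D$, which is automatic when $D=1$.

This assumption is unchanged if $\alpha$ is multiplied by a root of unity. Among all such multiples, choose one whose monic minimal polynomial over $\mathbb Q^{\rm ab}$ has coefficients in $F=\mathbb Q(\zeta_m)$ with $m$ as small as possible. Rename it $\alpha$. Then $m$ is odd or divisible by $4$.

Define $\sigma\in\operatorname{Gal}(F/\mathbb Q)$ and $\ell\in\{2,4\}$ as follows.

* If $m$ is odd, put $\sigma(\zeta_m)=\zeta_m^2$ and $\ell=4$.
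* If $4\mid m$, put $\sigma(\zeta_m)=-\zeta_m$ and $\ell=2$. The fixed field of $\sigma$ is then $\mathbb Q(\zeta_{m/2})$.

In both cases,
$$\sigma(x)\equiv x^{\ell/2}\pmod2\qquad\text{for all }x\in\mathbb Z[\zeta_m].\tag{3.3}$$

Let $\alpha_1,\dots,\alpha_D$ be the conjugates of $\alpha$ over $\mathbb Q^{\rm ab}$, and put
$$G_q(T)=\prod_{j=1}^D(1-\alpha_j^qT)\in F[T],\qquad f=\big(G_\ell/G_2^\sigma\big)^{1/2}\in1+TF[[T]].$$
Write $G_1^\sigma=\prod_j(1-\alpha'_jT)$. The $\alpha_j'$ are conjugates of $\alpha$ over $\mathbb Q$, and
$$f=\prod_{j=1}^D(1-\alpha_j^\ell T)^{1/2}\,(1-\alpha_j'^{\,2}T)^{-1/2}.\tag{3.4}$$

### Step 2. The series $f$ is not rational

Suppose that $f$ is rational. The $D$ roots of $G_2^\sigma$ are simple, so each of them must be a root of $G_\ell$. Comparing degrees and constant terms gives $G_\ell=G_2^\sigma$.

If $\ell=4$, then $\alpha^4$ is a conjugate of $\alpha^2$. Hence $4\hat h(\alpha)=2\hat h(\alpha)$, and $\alpha$ is a root of unity. This is excluded.

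If $\ell=2$, then $G_1(T)G_1(-T)=G_1^\sigma(T)G_1^\sigma(-T)$. All four factors are irreducible over $F$, so $G_1^\sigma(T)=G_1(\pm T)$. With the plus sign, $G_1(T)$ is fixed by $\sigma$. With the minus sign, $G_1(\zeta_mT)$ is fixed by $\sigma$. Thus the minimal polynomial of $\alpha$ or of $\zeta_m\alpha$ has coefficients in $\mathbb Q(\zeta_{m/2})$. This contradicts the choice of $m$.

### Step 3. The finite places

Let $\|\cdot\|_v$ be the Gauss norm, so that $\|G_1\|_v=\prod_j\max(1,|\alpha_j|_v)$. Put $\rho_v=\|G_1\|_v^4\,\|G_1^\sigma\|_v^2$. Then
$$\sum_{v\nmid\infty}n_v\log\rho_v=6D\,E_{\rm fin}(\alpha).\tag{3.5}$$
We claim that $|f_j|_v\le\rho_v^{\,j}$ for all $j$. For $v\nmid2$ this follows from (3.4), because $(1-T)^{\pm1/2}$ has coefficients in $\mathbb Z[1/2]$.

Let $v\mid2$, and let $O\subset F$ be the valuation ring of $v$. By (3.3), $\sigma$ preserves every prime ideal above $2$. So $\sigma$ preserves $|\cdot|_v$, and (3.3) holds in $O$.

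For $H=H_0(T^2)+TH_1(T^2)\in O[T]$, let $\Gamma H=H_0^2-TH_1^2$ be its Graeffe transform. Thus $(\Gamma H)(T^2)=H(T)H(-T)$. The definition gives two properties:

* If $H\equiv H'\pmod2$, then $\Gamma H\equiv\Gamma H'\pmod4$.
* Modulo $2$, $\Gamma H$ is obtained by squaring each coefficient of $H$.

Choose $c\in F^\times$ so that $H=cG_1$ has Gauss norm $1$. If $\ell=2$, then $H\equiv H^\sigma\pmod2$, so $\Gamma H\equiv\Gamma H^\sigma\pmod4$. If $\ell=4$, then $\Gamma H\equiv H^\sigma\pmod2$, so $\Gamma^2H\equiv\Gamma H^\sigma\pmod4$.

Put $a=c^\ell$ and $b=\sigma(c)^2$. In both cases we have shown that
$$aG_\ell,\ bG_2^\sigma\in O[T],\qquad aG_\ell\equiv bG_2^\sigma\pmod4 .$$
The constant terms give $a,b\in O$ and $a\equiv b\pmod4$. It follows that $ab(G_\ell-G_2^\sigma)=4T\,R(T)$ for some $R\in O[T]$. Substituting $abT$ for $T$, we obtain
$$f(abT)^2=1+\frac{4T\,R(abT)}{G_2^\sigma(abT)}.$$
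The denominator lies in $1+TO[T]$, so the right-hand side lies in $1+4TO[[T]]$. Since $(1+4Y)^{1/2}\in\mathbb Z[[Y]]$, we get $f(abT)\in O[[T]]$. Finally,
$$|ab|_v^{-1}=\|G_1\|_v^\ell\,\|G_1^\sigma\|_v^2\le\rho_v.$$
This proves the claim.

### Step 4. The infinite places

Extend each $\iota:F\to\mathbb C$ to $\overline{\mathbb Q}$. Let $K_\iota$ be the hedgehog with the $2D$ tips $\iota(\alpha_j)^\ell$ and $\iota(\alpha_j')^2$. Its complement is connected. The functions $(1-a/z)^{\pm1/2}$ are holomorphic outside $[0,a]$. So (3.4) shows that $(\iota f)(1/z)$ is holomorphic outside $K_\iota$.

By (3.2), the quantity $\Lambda$ of Proposition 2.1 for $K_\iota$ is at most
$$8\sum_j\log\cosh(\log^+|\iota\alpha_j|)+2\sum_j\log\cosh(\log^+|\iota\alpha'_j|).$$
The average of this expression over $\iota$ is $10D\,E_\infty(\alpha)$.

Apply Proposition 2.1 with $s=2D$. Together with (3.1) and (3.5), it gives
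$$0\le\kappa\Big(10D\,E_\infty(\alpha)-\frac5{36D}\Big)+6D\,E_{\rm fin}(\alpha)\le\kappa\Big(10D\,E(\alpha)-\frac5{36D}\Big).$$
Hence $E(\alpha)\ge1/(72D^2)$. ∎

### The bounds for $\mathfrak c$

Let $\varepsilon$ be a unit of degree $d$ which is not a root of unity. Apply Theorem C to $\varepsilon$ and $\varepsilon^{-1}$, and use $\log\cosh t\le t^2/2$:
$$\frac1{36d^2}\le E(\varepsilon)+E(\varepsilon^{-1})=\frac1d\sum_j\log\cosh(\log|\varepsilon_j|)\le\frac{S(\varepsilon)}{2d^2}.$$
Thus $\mathfrak c\ge1/18$. The conjugates of $\theta_0$ have moduli $\theta_0,\theta_0^{-1/2},\theta_0^{-1/2}$. Therefore $\mathfrak c\le\frac92(\log\theta_0)^2<0.356$.

## 4. Proof of Theorem B

### Part (i)

Discard the zero coordinates and write $\xi=(\xi_1:\dots:\xi_M)$. We may assume that $\alpha=\xi_1/\xi_2$ is not a root of unity. Its degree over $\mathbb Q^{\rm ab}$ is at most $D$.

For real numbers $u_1,\dots,u_M$ with mean $\bar u$, we have
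$$\frac12\log\Big(\frac1M\sum_je^{2u_j}\Big)\ge\bar u+\frac{\log\cosh(u_1-u_2)}M,\qquad\max_ju_j\ge\bar u+\frac{|u_1-u_2|}M .$$
For the first inequality, replace $e^{2u_1}$ and $e^{2u_2}$ by two copies of their mean $e^{u_1+u_2}\cosh(u_1-u_2)$, and apply the arithmetic–geometric mean inequality. The second follows from $\sum_j(\max u-u_j)\ge|u_1-u_2|$.

Take $u_j=\log|\xi_j|_v$ and sum over all places. The terms $\bar u$ disappear by the product formula, leaving
$$h(\xi)-\frac12\log M\ge\frac{E(\alpha)+E(\alpha^{-1})}M .\tag{4.1}$$
Theorem C now gives the lower bound in (i).

We note in passing that $\log\cosh$ is convex and $1$-Lipschitz, so (4.1) implies
$$h(\xi)-\frac12\log M\ge\frac1M\log\cosh\big(2\hat h(\alpha)\big).\tag{4.2}$$
This is the inequality used for the comparison in §1.1.

For sharpness, let $\omega=(1+\sqrt5)/2$ and $t=(\log\omega)/D$. The point $\xi=(1:\dots:1:\omega^{1/D})\in\mathbb P^{M-1}$ is non-torsion and has degree at most $D$. The number $\omega^{1/D}$ is a unit. Half of its conjugates have modulus $e^t$, and half have modulus $e^{-t}$. By convexity, $\sinh t\le\sinh(\log\omega)/D=1/(2D)$. Therefore
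$$h(\xi)-\frac12\log M=\frac14\log\Big(1+\frac{4(M-1)}{M^2}\sinh^2t\Big)<\frac1{4MD^2}.$$

### Part (ii)

Recall the orbit decomposition $X_A=\bigsqcup_PX_P^\circ$, indexed by the faces $P$ of $\operatorname{Conv}(A)$; see [So, §2]. The orbit $X_P^\circ$ has dimension $\dim P$. It consists of the points whose coordinates are $t^a$ for $a\in A\cap P$ and $0$ otherwise, where $t\in\mathbb G_m^n$.

The next lemma is Sombra's argument, applied to a subset of $X_A$.

**Lemma 4.1.** *Suppose that $\Sigma\subset X_A(\overline{\mathbb Q})$ is stable under the torsion subgroup of $\mathbb G_m^n$. With $k=r-i+1$, we have*
$$\mu_i(\Sigma)=\min_{\dim P\ge k}\ \inf\{h(\xi):\xi\in\Sigma\cap X_P^\circ\}.$$

*Proof.* Taking for $W$ the union of the orbits of dimension less than $k$ proves the inequality $\ge$.

Conversely, let $W$ be closed of dimension less than $k$, and let $\xi\in\Sigma\cap X_P^\circ$ with $\dim P\ge k$. The torsion translates of $\xi$ belong to $\Sigma$, have height $h(\xi)$, and are Zariski dense in $X_P^\circ$. So one of them lies outside $W$. ∎

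Every face $P$ of dimension at least $k$ satisfies $|A\cap P|\ge N_A(k)$. The function $M\mapsto\frac12\log M+1/(36MD^2)$ is increasing for $M\ge1$. So part (i) and Lemma 4.1 give the first inequality in (ii). The second holds because $d^{\rm ab}(\xi)\le d(\xi)$. ∎

## 5. Proof of Theorem A

We first treat a single torus, with a more general height. Let $k\ge1$, and let $\Psi(u)=\max_{x\in Q}\langle x,u\rangle$ be the support function of a polytope $Q\subset\mathbb R^k$. Call a function $\psi:\mathbb R^k\to\mathbb R$ *admissible* if:

* $\psi$ is convex and of class $C^2$;
* $\psi-\Psi$ is bounded;
* the quadratic form $q(u)=\frac12\operatorname{Hess}\psi(0)(u,u)$ is positive definite.

For $t\in\mathbb G_m^k(\overline{\mathbb Q})$, write $\log|t|_v=(\log|t_1|_v,\dots,\log|t_k|_v)$. Put
$$h_\psi(t)=\sum_{v\mid\infty}n_v\,\psi(\log|t|_v)+\sum_{v\nmid\infty}n_v\,\Psi(\log|t|_v),\qquad V(\psi)=\min_{0\ne w\in\mathbb Z^k}q(w).$$

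**Theorem 5.1.** *If $\psi$ is admissible, then, as $D\to\infty$,*
$$\inf\{h_\psi(t):t\text{ non-torsion},\ [\mathbb Q(t):\mathbb Q]\le D\}=\psi(0)+\frac{\mathfrak c\,V(\psi)+o(1)}{D^2}.$$

We use the following case of the Amoroso–David theorem [AD]; an explicit form is [AV, Corollary 1.6]. *There are absolute constants $c_1,c_2>0$ such that any two multiplicatively independent numbers $\beta_1,\beta_2$ in a number field of degree at most $D$ satisfy*
$$\hat h(\beta_1)\hat h(\beta_2)\ge c_1D^{-1}(\log3D)^{-c_2}.\tag{5.1}$$

*Proof of Theorem 5.1.* Put
$$\phi(u)=\psi(u)-\psi(0)-\langle\nabla\psi(0),u\rangle,\qquad\Phi(u)=\Psi(u)-\langle\nabla\psi(0),u\rangle.$$
Then $\phi(u)=(1+o(1))q(u)$ as $u\to0$. By convexity, there is $c>0$ such that, for all $u$,
$$\phi(u)\ge c\min(|u|^2,|u|),\qquad\Phi(u)=\lim_{s\to\infty}\frac{\phi(su)}s\ge c|u|.\tag{5.2}$$
The product formula gives
$$h_\psi(t)-\psi(0)=\sum_{v\mid\infty}n_v\,\phi(\log|t|_v)+\sum_{v\nmid\infty}n_v\,\Phi(\log|t|_v).\tag{5.3}$$
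Every term on the right is non-negative.

**Upper bound.** Fix a unit $\varepsilon$ of degree $d$ which is not a root of unity. Fix $w\in\mathbb Z^k$ with $q(w)=V(\psi)$. For $D\ge d$, put $m=\lfloor D/d\rfloor$ and choose $\eta$ with $\eta^m=\varepsilon$. The point $t=(\eta^{w_1},\dots,\eta^{w_k})$ is non-torsion and has degree at most $D$. By (5.3),
$$h_\psi(t)-\psi(0)=\frac1d\sum_{j=1}^d\phi\Big(\frac{\log|\varepsilon_j|}m\,w\Big)=\frac{S(\varepsilon)V(\psi)+o(1)}{D^2}.$$
Since $S(\varepsilon)$ can be taken arbitrarily close to $\mathfrak c$, the upper bound follows.

**Lower bound.** By the upper bound, it suffices to consider a sequence of non-torsion points $t=t(D)$, of degree $d\le D$, with $h_\psi(t)-\psi(0)=O(D^{-2})$.

If some coordinate of $t$ is not a unit, then a finite place of $\mathbb Q(t)$ contributes at least $c(\log2)/d$ to (5.3). This is impossible for large $D$. So all coordinates are units.

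For each of the $d$ embeddings $\iota:\mathbb Q(t)\to\mathbb C$, put $u_\iota=\log|\iota t|\in\mathbb R^k$. By (5.3), we have $\phi(u_\iota)=O(d/D^2)=O(1/D)$. By (5.2), it follows that $\max_\iota|u_\iota|\to0$. Hence
$$h_\psi(t)-\psi(0)=(1+o(1))\,\frac1d\sum_\iota q(u_\iota).\tag{5.4}$$
In particular, every coordinate satisfies
$$\hat h(t_j)\le\frac1d\sum_\iota|u_\iota|\le\Big(\frac1d\sum_\iota|u_\iota|^2\Big)^{1/2}=O(1/D).$$

By (5.1), any two coordinates of $t$ are multiplicatively dependent once $D$ is large. The group generated by the coordinates therefore has rank one. Choose an element $\varepsilon$ of this group which generates it modulo torsion. Then $t_j=\zeta_j\varepsilon^{w_j}$, with roots of unity $\zeta_j$ and $0\neq w\in\mathbb Z^k$.

The number $\varepsilon\in\mathbb Q(t)$ is a unit, is not a root of unity, and has degree $d'\le D$. Since $u_\iota=(\log|\iota\varepsilon|)\,w$, we get
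$$\frac1d\sum_\iota q(u_\iota)=q(w)\,\frac{S(\varepsilon)}{d'^{\,2}}\ge\frac{\mathfrak c\,V(\psi)}{D^2}.$$
Together with (5.4), this proves the lower bound. ∎

*Proof of Theorem A.* The bounds for $\mathfrak c$ were proved in §3.

Let $P$ be a face of dimension $j\ge1$, and put $B=A\cap P$. Translate $B$ so that it contains $0$, and identify $L_B$ with $\mathbb Z^j$. Then $t\mapsto(t^a)_{a\in B}$ is an isomorphism $\mathbb G_m^j\to X_P^\circ$ defined over $\mathbb Q$, under which torsion points correspond. It identifies $h$ with $h_\psi$, where
$$\psi(u)=\frac12\log\sum_{a\in B}e^{2\langle a,u\rangle},\qquad\Psi(u)=\max_{a\in B}\langle a,u\rangle .$$
Here $\psi(0)=\frac12\log|B|$ and
$$q(u)=\frac1{|B|^2}\sum_{\{a,b\}\subset B}\langle a-b,u\rangle^2.$$
So $\psi$ is admissible and $V(\psi)=V(B)$.

The height is invariant under torsion translation. By Theorem 5.1, the infimum of $h$ over the non-torsion points of $X_P^\circ$ with $d(\xi)\le D$ is therefore
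$$\frac12\log|A\cap P|+\frac{\mathfrak c\,V(A\cap P)+o(1)}{D^2}.$$
By Lemma 4.1, $\mu_i(X_A;D)$ is the minimum of these quantities over the finitely many faces of dimension at least $k$.

For large $D$, only faces with $|A\cap P|=N_A(k)$ can attain this minimum. Such faces have dimension exactly $k$, because a face of larger dimension contains a $k$-dimensional face and at least one further vertex. Among them, the least value of $V(A\cap P)$ is $V_A(k)$. ∎

**Remark 5.2.** Let $X$ be a smooth projective split toric variety over $\mathbb Q$, with an ample toric line bundle. Give the bundle a toric metric which is smooth and positively curved at infinity, and canonical at the finite places. On the orbit of each positive-dimensional face $P$, the height is $h_{\psi_P}$ for an admissible function $\psi_P$. The proof of Lemma 4.1 applies unchanged, so Theorem 5.1 gives
$$\mu_i(X;D)=\mu_i(X)+(\mathfrak c\,V+o(1))D^{-2}\qquad(1\le i\le\dim X).$$
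Here $\mu_i(X)$ is the minimum of $\psi_P(0)$ over the faces of dimension at least $\dim X-i+1$. The number $V>0$ is the least $V(\psi_P)$ among the faces attaining that minimum.

## 6. Proof of Corollary D

(i) The weights $n_v$ above any fixed place of $\mathbb Q$ add up to $1$. If $\alpha$ is a unit, then
$$h_p(\alpha)\ge h_2(\alpha)=\frac{S(\alpha)^{1/2}}d\ge\frac1{\sqrt{18}\,d}.$$
Otherwise, some finite place $v$ of $\mathbb Q(\alpha)$ satisfies $n_v\big|\log|\alpha|_v\big|\ge(\log2)/d$. Comparing the $L^p$ and $L^1$ norms on the places above the same rational prime gives $h_p(\alpha)\ge(\log2)/d$.

(ii) Let $\tau$ be the maximum of $\log|\alpha_j|$ over the conjugates of $\alpha$. If $\alpha^{-1}$ is not a conjugate of $\alpha$, Smyth's theorem [Sm] states that $\prod_j\max(1,|\alpha_j|)\ge\theta_0$. Hence $\tau\ge(\log\theta_0)/d$.

Suppose now that $\alpha^{-1}$ is a conjugate of $\alpha$. We prove by induction on $d$ that $\tau\ge1/(3d)$. This suffices, since $\log\theta_0<1/3$. If $\alpha^2$ has degree $d/2$, apply the induction hypothesis to $\alpha^2$.

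Otherwise, form $G_q$ and $f$ as in §3, using all $d$ conjugates over $\mathbb Q$, with $F=\mathbb Q$, $\sigma=\mathrm{id}$ and $\ell=4$. For $\ell=4$, Steps 2 and 3 use only (3.3), the simplicity of the roots of $G_2$, and the fact that the $\alpha_j$ are conjugates of $\alpha$. So $f\in\mathbb Z[[T]]$ and $f$ is not rational. By (3.1), the hedgehog with tips $\alpha_j^2$ and $\alpha_j^4$ has capacity at least $1$.

Let $\nu\ge1$ be the number of conjugates outside the unit circle. The set of conjugates is stable under $z\mapsto1/\bar z$. So there are $\nu$ conjugates inside the circle, and they lie on the same rays as those outside. Thus the hedgehog lies on at most $2(d-\nu)$ rays. Proposition 2.1 gives
$$\frac5{36(d-\nu)}\le2\nu\,(\log\cosh\tau+\log\cosh2\tau)\le5\nu\tau^2 .$$
Since $\nu(d-\nu)\le d^2/4$, we conclude that $\tau^2\ge1/(9d^2)$. ∎

For reciprocal algebraic integers with no conjugate on the unit circle, larger constants are known; see [Di] and Pritsker [Pr].
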